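\documentclass[10pt]{amsart}
\usepackage{geometry,amssymb,amsthm,hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\htt}{\mathrm{ht}}
\newcommand{\bu}{\mathbf u}
\newcommand{\ba}{\mathbf a}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\title[Rankin--Selberg periods and hybrid subconvexity]{Rankin--Selberg periods and the hybrid subconvexity problem for $\GL_2\times\GL_3$}
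\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an unconditional subconvex bound for the central value of $L(f\otimes\mathrm{Ad}(g),s)$ when $g$ has squarefree level and its weight is at most an arbitrary fixed power of that level. A second bound is uniform in the weight of $f$ and applies also in level one. The proof estimates a period for $\GL_4\times\GL_3$, using a small test vector at the ramified primes and Weyl differencing for unitary operators at the archimedean place.
\end{abstract}

\maketitle

\section{Introduction}

Consider a newform $f$ of weight $2k$ for $\Gamma_0(N_f)$ and a newform $g$ of weight $\ell+1$ for $\Gamma_0(N_g)$, generating automorphic representations $\pi$ and $\tau$. Our only standing assumption is that $N_g$ is squarefree. We study the size of the central value
\[
L(f\otimes\mathrm{Ad}(g),k)=L(\pi\otimes\ad(\tau),1/2).
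\]
When $N_f=1$, its analytic conductor is
\[
C(\pi\otimes\ad(\tau))\asymp N_g^4\,k^2(\ell+k)^2(1+|\ell-k|)^2 .
\]
The convex bound is $C(\pi\otimes\ad(\tau))^{1/4+\epsilon}$, and the subconvexity problem asks for an exponent below $1/4$.

For fixed $f$, this problem governs the rate in arithmetic quantum unique ergodicity. A logarithmic saving is known \cite{ST}; see \cite{Huang,Zenz} for recent consequences. Nelson \cite{N1} obtained a power saving for prime $N_g$, bounded $\ell$, and $\pi$ everywhere in the principal series, under the following assumption.

\medskip
\noindent{\bf Hypothesis (H):} for some $\delta_0>0$ and all unitary Hecke characters $\chi$,
\[
L(\tau\otimes\tau\otimes\chi,1/2)\ll C(\tau\otimes\tau\otimes\chi)^{1/4-\delta_0}C(\chi)^{O(1)}.
\]

Pal and de Vera-Piquero \cite[Theorem 1.2]{PV} extended this to holomorphic $f$ of odd squarefree level with $k\le \ell$ odd, still assuming (H) and keeping $\ell$ fixed. A bound of type (H) in prime level was announced by Munshi \cite{Munshi}, and Mitra \cite{Mitra} has treated symmetric squares of a different local type, for which the conductor does not drop. We use neither result.

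Our first theorem removes (H) and the restrictions on $f$. More importantly, it allows the weight of $g$ to grow like any power of the level.

\begin{theorem}\label{thm:one}
For every $B>0$ there are $\delta>0$ and $A\ge0$ such that
\[
L(\pi\otimes\ad(\tau),1/2)\ll_B C(\pi\otimes\ad(\tau))^{1/4-\delta}\,C(\pi)^A
\]
for all $f$ and $g$ as above with $\ell\le N_g^B$.
\end{theorem}

A subconvex bound in the level with polynomial dependence on the weight would give this only for small $B$. For large $B$, almost all of the conductor comes from the weight. The dependence on the weight of $f$ can be made subconvex as well.

\begin{theorem}\label{thm:two}
For every $\beta>0$ there are $\delta>0$ and $A\ge0$ such that
\[
L(\pi\otimes\ad(\tau),1/2)\ll_\beta C(\pi\otimes\ad(\tau))^{1/4-\delta}\,N_f^A
\]
whenever $k\le\ell/2$ and $N_g\min(k,\ell/k)\ge\ell^\beta$.
\end{theorem}

In level one this covers $\ell^\beta\le k\le\ell^{1-\beta}$. By comparison, the general theorem of \cite{N3} applies when $k$, $\ell$ and $\ell-k$ are comparable. For other hybrid estimates, obtained from moments, see \cite{HMQ,HK}. Both theorems follow from Theorem \ref{thm:main}, which includes Maass forms and also yields (H).

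The natural goal is Theorem \ref{thm:one} with no condition on $\ell$, and we do not reach it. Our $\delta$ is very small and tends to $0$ as $B\to\infty$. Nothing is proved here for fixed $f$ and $N_g=\ell^{o(1)}$.

We regard the square of the $L$-function as the Rankin--Selberg $L$-function of $\pi\boxplus\pi$ and $\ad(\tau)$, and apply Cauchy--Schwarz on $\PGL_4$. It then remains to show that the branches of a $\GL_3$-orbit through a typical point carry nearly orthogonal vectors. This scheme, combined with amplification \cite{DFI} and an average over the centre of the smaller group, comes from Nelson \cite{N2} and Marshall \cite{Marshall}; see also \cite{HN,Yang}. Eisenstein series are used to produce a power of an $L$-function in \cite{N3}, and our microlocal point of view is that of \cite{NV}.

In our problem the conductor drops both at the primes dividing $N_g$ and at infinity. Two ingredients compensate for this. At $p\mid N_g$ we use a vector that generates a representation of $\GL_4(\F_p)$ of dimension about $p^4$, rather than $p^6$. For fixed $f$ this suffices when $N_g>\ell^{4+\epsilon}$. At infinity, a sum of parallel branches is almost an eigenvector of certain unitary operators, and we apply Weyl--van der Corput differencing to their commutators. This treats $\ell^\epsilon<N_g<\ell^{4-\epsilon}$. A counting argument bridges the two ranges.

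Section \ref{sec:not} fixes notation, and Section \ref{sec:mass} draws some consequences of Rankin--Selberg theory. Section \ref{sec:period} states the general theorem and reduces it to an estimate for branches. The test vectors are chosen in Section \ref{sec:test}, and the two local orthogonality estimates are proved in Section \ref{sec:local}. Section \ref{sec:global} completes the proof, and Section \ref{sec:app} deduces the theorems above.

\section{Notation}\label{sec:not}

Let $\A$ be the adeles of $\Q$ and $\psi$ the standard additive character. Put $G=\GL_4$, $\bar G=\PGL_4$ and $H=\GL_3$, with $\GL_{n-1}$ always embedded in the upper left corner of $\GL_n$. We write $[H]=H(\Q)\backslash H(\A)$, and similarly for other groups, and $N$ for the upper unipotent subgroup of any $\GL_n$. Matrices act on the right on rows, whose standard basis is $e_1,e_2,\dots$. For a column $u$ of length three, put $n(u)=\left(\begin{smallmatrix}1_3&u\\0&1\end{smallmatrix}\right)$. The stabilizer $P=\{hn(u)\}$ of $e_4$ has left Haar measure $dh\,du$.

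In Sections \ref{sec:mass}--\ref{sec:global}, $\tau$ is any non-dihedral unitary cuspidal representation of $\GL_2(\A)$, so that $\Pi=\ad(\tau)$ is cuspidal and self-dual \cite{GJ}. The representation $\pi$ of $\GL_2(\A)$ is either unitary cuspidal, or $\chi\boxplus\chi$ with $\chi$ a unitary Hecke character.

Let $q\ge1$ be a squarefree integer prime to $6$ such that, for $p\mid q$, $\tau_p$ is a twist of the Steinberg representation and $\pi_p$ is unramified. Then $\Pi_p$ is the Steinberg representation, of conductor $p^2$. Let $M$ be the arithmetic conductor of $\pi$ times the prime-to-$q$ part of that of $\tau$. If $\Pi_\infty$ and $\pi_\infty$ have infinitesimal characters $(\nu,0,-\nu)$ and $(\mu_1,\mu_2)$, we set
\[
T=1+|\nu|,\qquad K=1+|\mu_1|+|\mu_2|,\qquad Q=1+T^2/K^2,\qquad C=q^4K^6Q^2 .
\]
Thus $C(\pi\otimes\Pi)\ll M^{O(1)}C$. In view of the convex bound, we assume that $C$ is large and $M\le C$. The notation $X\lesssim Y$ means $X\ll_\epsilon M^{O(1)}C^{O(\epsilon)}Y$, where the small number $\epsilon>0$ is chosen after all other exponents.

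Let $\Sigma=\pi|\cdot|^{it}\boxplus\pi|\cdot|^{-it}$ with $t\ne0$ small. If $\pi=\chi\boxplus\chi$, take four distinct small twists of $\chi$ instead. Then $\Sigma$ is realized by generic Eisenstein series on $G$. All estimates are uniform in the twists, which tend to $0$ at the end.

We use the following standard facts.
\begin{itemize}
\item[(i)] On the Whittaker model of a generic irreducible unitary representation of $\GL_n$ over a local field, the norm $\|W\|^2=\int_{N\backslash\GL_{n-1}}|W|^2$ is invariant \cite{Bernstein,Baruch}. Every element of $C_c^\infty(N\backslash\GL_{n-1},\psi)$ is the restriction of a unique Whittaker function (\cite{BZ}, \cite[Proposition 5]{Jacquet}).
\item[(ii)] The local exponents of $\pi$ and $\tau$ are at most $7/64$ \cite{KS,BB}. The $p$-adic essential vector satisfies $W(1)=1$ and is given on $\GL_{n-1}$ by Shintani's formula in the parameters of the standard $L$-factor \cite{Matringe}. Hence the essential vectors of $\Sigma_p$ and $\Pi_p$ have norm $\asymp1$.
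\item[(iii)] $L(\sigma\otimes\sigma^\vee,1+\epsilon)\lesssim1$ for $\sigma=\Sigma,\Pi$ \cite{Li}. Hence $L(\Sigma\otimes\Pi,s)\lesssim(1+|s|)^{O(1)}C^{1-\mathrm{Re}(s)}$ in the critical strip.
\end{itemize}
The automorphic form with Whittaker function $W$ is written $\Psi_W$ for $\Sigma$ and $\varphi_W$ for $\Pi$. The norm of a global $W$ is taken over the places dividing $2qM\infty$ or its level.

\section{Masses of automorphic forms}\label{sec:mass}

Let $\|\cdot\|_6$ be an archimedean Sobolev norm of order six. A family $(W_i)$ of Whittaker functions, indexed by a measure space, is \emph{tame of size $m$} if each $W_i$ has level $C^{O(1)}$ and
\[
\int\|W_i\|^2\,di\le m,\qquad\int\|W_i\|_6^2\,di\le C^{O(1)}m .
\]
A lattice in $\A_f^n$ is tame if it lies between $c\hat\Z^n$ and $c^{-1}\hat\Z^n$ for an integer $c\le C^{O(1)}$. A symmetric convex body in $\R^n$ is tame if it lies between balls of radii $C^{-O(1)}$ and $C^{O(1)}$.

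\begin{lemma}\label{lem:RS}
Let $W$ have level $C^{O(1)}$. Let $\Phi$ be the characteristic function of $B\times\Lambda$, where $\Lambda\subset\A_f^3$ is a tame lattice and $B\subset\R^3$ lies in the ball of radius $C^{O(1)}$. Then
\[
\int_{[H]}|\varphi_W(h)|^2\sum_{0\ne x\in\Q^3}\Phi(xh)\,|\det h|^{1+\epsilon}dh\lesssim\|W\|^{2-\epsilon}\|W\|_6^\epsilon\int\Phi .
\]
The same holds for $\Psi_W$ on $[G]$, provided that $W_2$ has compact support on $N\backslash H$, is fixed by a principal congruence subgroup $J_2$, and $\Phi_2$ is the characteristic function of $e_4J_2$.
\end{lemma}

\begin{proof}
In the second case $W_2$ lies in the bottom piece of the Bernstein--Zelevinsky filtration. So all degenerate Fourier coefficients of $\Psi_W$ vanish at points whose component at $2$ lies in $PJ_2$. In both cases the integral therefore unfolds as in \cite{JS}. Its unramified part is bounded by (iii). The remaining part is at most $C^{O(\epsilon)}\int\Phi$ times
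\[
\sup_\kappa\int_{N\backslash\GL_{n-1}}|W(g\kappa)|^2|\det g|^\epsilon\,dg,
\]
with $\kappa$ in the maximal compact subgroup. At the finite places $|\det g|\le C^{O(1)}$ on the support. At infinity, multiplication by a simple root is effected by a bounded element of the Lie algebra, so $\|\det\cdot\,\kappa W\|\ll\|W\|_6$. H\"older's inequality finishes the proof.
\end{proof}

For $g\in[\bar G]$, let $\htt(g)$ be the ratio of the largest to the smallest successive minimum of the associated lattice in $\R^4$. Take $B$ to be the unit ball. Once the central variable is small enough that $|\det g|\le(C\htt(g))^{-O(1)}$, we have $\sum_x\Phi(xg)\gg|\det g|^{-1}\int\Phi$. Hence a tame family of size $m$ as in the second case of the lemma satisfies
\begin{equation}\label{eq:Psi}
\int\!\!\int_{[\bar G]}|\Psi_{W_i}(g)|^2\,\htt(g)^{-\epsilon}dg\,di\lesssim m .
\end{equation}

For $X=C^{O(1)}$, a \emph{mass of size $m$ at $X$} is a measure
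\[
d\mu=|\varphi_{W_i}(h)|^2\,\mathbf 1_{X|\det h|\asymp1}\,dh\,di
\]
with $(W_i)$ tame of size $m$. A lattice $\Lambda\subset\A_f^3$ of rows gives a lattice
\[
\Lambda(h)=\{xh_\infty:x\in\Q^3,\ xh_f\in\Lambda\}\subset\R^3
\]
of density $\asymp X\vol(\Lambda)$. For columns we use $h^{-1}x$, and the density is $\asymp\vol(\Lambda)/X$.

\begin{corollary}\label{cor:lattice}
Let $\mu$ be a mass of size $m$. Let $\Lambda$ and $B$ be tame, possibly depending on $i$, and suppose that $\vol(B)$ times the density is $\asymp E$. Then:
\begin{itemize}
\item[a)] $\mu$ has total measure $\lesssim m$, and the set where $\Lambda(h)\cap B\ne0$ has measure $\lesssim mE$.
\item[b)] There is a function $\alpha\ge1$ with $\mu(\alpha>Y)\lesssim mY^{-3}$ such that the successive minima of $\Lambda(h)$ with respect to $E^{-1/3}B$ lie in $[1/\alpha,\alpha]$.
\item[c)] The number of non-zero points of $\Lambda(h)\cap B$ in a coset of a sublattice of index $c$ is
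\[
\ll E/c+\alpha(E^{2/3}+E^{1/3}).
\]
\end{itemize}
\end{corollary}

\begin{proof}
The involution $h\mapsto{}^th^{-1}$ preserves $\Pi$ and its norm, so rows and columns play the same role. Part a) follows from Lemma \ref{lem:RS} and Minkowski's theorem. Applying a) to small dilates of $B$ and of its polar body gives b), by transference. For c), bound the count by the number of points of the sublattice in $2B$. This is $\ll\prod_j(1+E^{1/3}/\lambda_j)$, where the minima of the sublattice satisfy $\lambda_1\gg1/\alpha$, $\lambda_1\lambda_2\gg1/\alpha$ and $\lambda_1\lambda_2\lambda_3\asymp c$. The term $1$ can be dropped, since the count vanishes unless $\alpha E^{1/3}\ge1$.
\end{proof}

For three such functions and any set $\mathcal B$, H\"older's inequality gives
\begin{equation}\label{eq:Holder}
\int_{\mathcal B}\alpha_1\alpha_2\alpha_3^{O(\epsilon)}d\mu\lesssim m^{3/4}\mu(\mathcal B)^{1/4}.
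\end{equation}

\section{Rankin--Selberg periods and the main estimate}\label{sec:period}

\begin{theorem}\label{thm:main}
For every $\beta>0$ there is $\delta>0$ such that
\[
L(\pi\otimes\ad(\tau),1/2)\ll_\beta M^{O(1)}C^{1/4-\delta}\qquad\text{whenever}\quad q\min(K,Q)\ge C^\beta .
\]
\end{theorem}

At each place $p\le\infty$ we shall choose:
\begin{itemize}
\item a subgroup $J_p$ of the standard maximal compact subgroup of $G(\Q_p)$, and a finite-dimensional $J_p$-stable subspace $V_p\subset\Sigma_p$;
\item a linear map $W\mapsto\phi_W$ from $V_p$ to Schwartz functions $\Q_p^3\to\Pi_p$;
\item a subset $\cX_p$, of positive measure, of the $J_p$-orbit of $e_4$ in $\mathbb P^3(\Q_p)$.
\end{itemize}
For $p\nmid2qM\infty$ we take $J_p=G(\Z_p)$, $\cX_p=\mathbb P^3(\Q_p)$, the spherical line $V_p$, and $\mathbf 1_{\Z_p^3}$ times the spherical vector of $\Pi_p$. Dropping the subscript denotes the product over all places, and $\sum_W$ denotes a sum over an orthonormal basis. Put
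\[
Z(W,W',s)=\int_{N\backslash H(\Q_p)}W\overline{W'}\,|\det|^{s-1/2},\qquad
Z_p(s)=\sum_W\int Z(n(u)W,\phi_W(u),s)\,du,
\]
and $z(s)=Z_\infty(s)\prod_{p\mid2qM}Z_p(s)/L(\Sigma_p\otimes\Pi_p,s)$.

Fix $\omega\in C_c^\infty(\R_{>0})$ with $\int\omega\,d^\times y=1$. Define a $V$-valued function and a period by
\begin{gather}
F_X(h,u)=\omega(X|\det h|)\sum_W\overline{\varphi_{\phi_W(u)}(h)}\,W,\nonumber\\
I(X)=\int_{[H]\times\A^3}\Psi_{F_X(h,u)}(hn(u))\,dh\,du.\label{eq:I}
\end{gather}
The family $(\phi_W(u))$ will be tame of some size $m$, so that $\|F_X\|^2dh\,du$ is dominated by a mass of size $m$. Our choices will also satisfy
\begin{equation}\label{eq:z}
z(s)\lesssim|z(1/2)|\,(C/X_0)^{\mathrm{Re}(s)-1/2}\qquad(1/4\le\mathrm{Re}(s)\le3/4)
\end{equation}
for a certain $X_0$. By Rankin--Selberg theory \cite{JPSS}, $\int I(X)X^{1/2-s}d^\times X$ equals $L(\Sigma\otimes\Pi,s)z(s)$ times a Mellin transform of $\omega$. Mellin inversion and (iii) give
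\[
I(X)\lesssim|z(1/2)|\,C^{1/2}\min(X/X_0,X_0/X)^{1/4}.
\]
Therefore, for any $\eta_0>0$,
\begin{equation}\label{eq:afe}
|L(\Sigma\otimes\Pi,1/2)|^2\lesssim C^{1-\eta_0/2}+\sup_{C^{-\eta_0}\le X/X_0\le C^{\eta_0}}|I(X)/z(1/2)|^2 .
\end{equation}

For $x\in\cX$ choose $\kappa_x\in J$ carrying $e_4$ to $x$. A \emph{branch} through $g\in G(\A)$ is a triple $(h,u,x)\in[H]\times\A^3\times\cX$ such that $hn(u)\kappa_x$ and $g$ have the same image in $[\bar G]$. Let
\[
\Xi(g)=\sum_{\text{branches}}\kappa_x^{-1}F_X(h,u),
\]
each term being multiplied by the appropriate value of the central character, which has modulus one. We have $\Psi_W(g)=\Psi_{\kappa^{-1}W}(g\kappa)$, and $dh\,du\,dx$ is a Haar measure on $\bar G(\A)$. Hence $\vol(\cX)I(X)=\int_{[\bar G]}\Psi_{\Xi(g)}(g)\,dg$. Cauchy--Schwarz and \eqref{eq:Psi} now give
\begin{equation}\label{eq:CS}
\Big|\frac{I(X)}{z(1/2)}\Big|^2\lesssim D\,\mathfrak m,\qquad
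D=\frac{m\dim V}{\vol(\cX)|z(1/2)|^2},\qquad
\mathfrak m=\frac1{m\,\vol(\cX)}\int_{[\bar G]}\|\Xi\|^2\,\htt^\epsilon .
\end{equation}
In forming $\Xi$ we may replace $F_X$ by any function having the same period \eqref{eq:I}. The quantity $D$ is local, while $\mathfrak m$ is an effective number of branches.

\section{Choice of the test vectors}\label{sec:test}

\subsection{Primes dividing $2M$}

We use a variant of Howe's vectors. Let $W'$ be the essential vector of $\Pi_p$, and let $n_i(x)$ be the unipotent matrix with $x$ above the diagonal in column $i+1$. Start from the essential vector $W$ of $\Sigma_p$. For $i=1,2,3$ in turn, replace $W$ by the average of $\psi(-x_i)n_i(x)W$ over $x\in p^{-r_i}\Z_p^i$. On $\GL_i$ this multiplies $W(g)$ by the indicator of $e_ig\equiv e_i\pmod{p^{r_i}}$. Choose $1\le r_1\le r_2\le r_3$ successively so that the principal congruence subgroups of level $p^{r_i}$ fix $W'$ and the previous $W$.

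By induction, the final $W|_H$ is supported on $N$ times the principal congruence subgroup of level $p^{r_1}$. On that subgroup it takes only the values $0$ and $1$, and it equals $1$ at level $p^{r_3}$. So $Z(W,W',s)$ is a constant $\ge p^{-O(r_3)}$, while $\|W\|\ll1$.

Take $V_p=\C W$, a principal congruence subgroup $J_p$ of level $p^r>1$ fixing $W$, the full orbit $\cX_p$, and $\phi_W=p^{3r}\mathbf 1_{p^r\Z_p^3}W'$. We can arrange $r,r_3\ll\mathrm{ord}_p(2M)$. These primes therefore contribute $\lesssim1$ to $D$ and to \eqref{eq:z}.

\subsection{Primes dividing $q$}

Let $W^0\in\Sigma_p$ be the spherical vector, and put $W_\Lambda=gW^0$ for a lattice $\Lambda=\Z_p^4g^{-1}$. Suppose that $\Lambda$ has position $(1,0,0,-1)$ relative to $\Z_p^4$. The images in $\F_p^4$ of $p\Lambda$ and of $\Lambda\cap\Z_p^4$ are a line $\mathsf y(\Lambda)$ and a hyperplane $\mathsf h(\Lambda)$ containing it. Each such flag comes from $p$ lattices. For a plane $\mathsf p\subset\F_p^4$ set
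\[
W_{\mathsf p}=\sum_{\mathsf y(\Lambda)\subset\mathsf p\subset\mathsf h(\Lambda)}W_\Lambda .
\]
If $\Lambda_{\mathsf p}\subset\Z_p^4$ is the preimage of $\mathsf p$, the $O(p^3)$ lattices in this sum are planes in $p^{-1}\Lambda_{\mathsf p}/\Lambda_{\mathsf p}$. Each has position $(1,0,0,-1)$ relative to $O(p^2)$ of the others, and $(1,1,-1,-1)$ relative to the rest. By Macdonald's formula and (ii), the corresponding inner products are $O(p^{-3+7/32})$ and $O(p^{-4+7/16})$. Thus $\|W_{\mathsf p}\|^2\ll p^3$.

In the span of the $W_{\mathsf p}$, let $V^\natural$ be the orthogonal complement of the vectors $\sum_{\mathsf p\supset\mathsf y}W_{\mathsf p}$, where $\mathsf y$ runs over lines. Let $W_{\mathsf p}^\natural$ be the projection of $W_{\mathsf p}$ to $V^\natural$. The vectors $W^\natural_{\mathsf p}$ with $\mathsf p\supset\mathsf y$ sum to zero and are permuted doubly transitively, so their mutual inner products are $\le0$. Hence
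\[
W^*=\sum_{e_3\in\mathsf p\subset\langle e_2,e_3,e_4\rangle}W^\natural_{\mathsf p}\qquad\text{satisfies}\qquad\|W^*\|^2\ll p^4 .
\]
Let $W^{\St}\in\Pi_p$ be a unit vector fixed by the standard Iwahori subgroup $I$. It generates the Steinberg representation $\St$ of $H(\F_p)$, of dimension $p^3$. Put $U_0=\{u\in\Z_p^3:p\mid u_3\}$.

\begin{proposition}\label{prop:zeta}
We have $Z(W^*,W^{\St},s)=c\,p^{4(s-1/2)}L(\Sigma_p\otimes\Pi_p,s)$, with $|c|\asymp p^{1/2}$.
\end{proposition}

\begin{proof}
The vectors removed in forming $V^\natural$ span a quotient of $\C[\mathbb P^3(\F_p)]$. This does not contain $\St$, since its invariants under the centre of $H(\F_p)$ are $\C\oplus\C[\mathbb P^2(\F_p)]^{\oplus2}$. So we may replace $W^\natural_{\mathsf p}$ by $W_{\mathsf p}$.

Suppose that $e_4\in\mathsf h(\Lambda)$ or $\mathsf y(\Lambda)=\langle e_3\rangle$. Then $\|e_4g\|\,\|g^{-1}\,{}^te_4\|\le p$, so $W_\Lambda$ is a multiple of $hn(u)W^0$ with $\|u\|\le p$. This vector is fixed by a conjugate of the transposed mirabolic congruence subgroup of level $p$ in $H$. As $\Pi_p$ has conductor $p^2$, its period vanishes.

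The remaining $p^4$ lattices form one orbit under $I\,n(U_0)$. Indeed, $n(U_0)$ moves $\mathsf h(\Lambda)$ to $\{x_4=0\}$, then $I$ moves $\mathsf y(\Lambda)$ to $\langle e_2\rangle$, and $n(p\Z_p^3)$ is transitive on the lattices with this flag. A representative is $g=\mathrm{diag}(1,p,1,p^{-1})$. Put $\mathbf d=\mathrm{diag}(p,p^2,p)$. Averaging over $U_0$, the period is, up to a constant of modulus one,
\[
p^4\int_{N\backslash H}W^0(h\mathbf d)\,\overline{W^{\St}(h)}\;\mathbf 1_{\Z_p\times\Z_p\times p^{-1}\Z_p}(e_3h)\,|\det h|^{s-1/2}dh .
\]
The part with $e_3h\in\Z_p^3$ vanishes, because $W^0(h\mathbf d)\mathbf 1_{\Z_p^3}(e_3h)$ is invariant under a non-minimal parahoric subgroup. In the rest, replace $h$ by $h\mathbf d^{-1}$. The last row then ranges over $p\Z_p\times p^2\Z_p\times\Z_p^\times$. The identity matrix with its last row so replaced fixes both $W^0$ and $W'=\mathbf d^{-1}W^{\St}$. We obtain a constant $\asymp p$ times
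\[
p^{4(s-1/2)}\int_{N\backslash\GL_2}W^0\,\overline{W''}\,|\det|^{s-3/2},
\]
where $W''$ is the average of $W'$ over $\GL_2(\Z_p)$.

The vector $W''$ is fixed by the mirabolic congruence subgroup of level $p^2$, so it is a multiple of the essential vector. It is the mean of $p+1$ unit vectors. Their mutual inner products are $-p^{-3}$, because the conjugate by $\mathbf d$ of the transposition $(1\,2)$ has length three in the affine Weyl group. Thus $\|W''\|\asymp p^{-1/2}$. For the essential vector itself, (ii) shows that the last integral is $L(\Sigma_p,s+1)=L(\Sigma_p\otimes\Pi_p,s)$.
\end{proof}

We make one of the following two choices, the same for all $p\mid q$. In both, $\cX_p$ is the full orbit.

\smallskip\noindent\emph{Choice I.} Let $J_p$ be the stabilizer of the flag $\langle e_3\rangle\subset\langle e_2,e_3,e_4\rangle$ modulo $p$. Let $V_p=\C W^*$, with a unit vector mapped to $p\,\mathbf 1_{U_0}W^{\St}$. The local factors of $m$, $\dim V$, $\vol(\cX)^{-1}$ and $|z(1/2)|^{-2}$ are $p$, $1$, $O(p)$ and $O(p^3)$.

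\smallskip\noindent\emph{Choice II.} Let $J_p=G(\Z_p)$ and $V_p=V^\natural$. The $\St$-isotypic component of $W^*$ is $I$-fixed, so it generates a single copy $V^{\St}$ of $\St$. Let $\iota$ be the orthogonal projection to $V^{\St}$, followed by an equivariant isometry onto the span of $H(\Z_p)W^{\St}$. Put $\phi_W(u)=\mathbf 1_{\Z_p^3}(u)\,\iota(n(u)W)$. By Schur's lemma, $Z_p(s)$ is $p^3$ times the period of the two unit $I$-fixed vectors. The four local factors are now $p^3$, $O(p^4)$, $1$ and $O(p^{-3})$. Note that $n(u)F_X(h,u)$ lies in $V^{\St}$ at $p$.

\subsection{The archimedean place}\label{sec:arch}

The Hilbert space of $\Sigma_\infty$ is $\mathcal K=L^2(N\backslash H(\R),\psi)$. By (i) and Plancherel, with suitably normalized measures,
\[
\mathcal J\phi(h)=|\det h|^{1/2}\int_{\R^3}\phi(u)(h)\,\psi(-e_3hu)\,du
\]
is an isometry of $L^2(\R^3;\Pi_\infty)$ onto $\mathcal K$. Compactly supported smooth functions correspond to Schwartz functions, and
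\begin{equation}\label{eq:Zinf}
\int Z(n(u)W,\phi(u),s)\,du=\langle|\det|^{s-1}W,\mathcal J\phi\rangle .
\end{equation}
Multiplication by the coordinates of $u$ defines a column $\bu$ of three commuting self-adjoint operators on $\mathcal K$.

Choose $S$ with $KC^{c}\le S\le C$ for some fixed $c>0$, and put
\[
\hbar=1/(2\pi S),\qquad\mathsf c=-\hbar^2\nu^2\in\R,\qquad R=1+T^2/S^2 .
\]
We rescale Whittaker functions on the left by $\mathrm{diag}(S^3,S^2,S)$. This replaces $\psi(x)$ by $e^{ix/\hbar}$, and $\det$ by $S^6\det$. We then use the semiclassical calculus \cite{Zworski} in a fixed chart of the six-dimensional manifold $N\backslash H(\R)$.

Let $\mathcal O$ be the set of nilpotent $\xi\in\mathrm M_4(\R)$ for which $e_4$ is cyclic. Write $\xi=\left(\begin{smallmatrix}\xi_3&*\\y&*\end{smallmatrix}\right)$. Let $\ba(\xi)\ne0$ be the column of length three determined by
\begin{equation}\label{eq:a}
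e_4\,\xi^j\tbinom{\ba}{0}=\delta_{j,2}\qquad(0\le j\le3).
\end{equation}

\begin{lemma}\label{lem:diff}
The phase space of $\mathcal K$ can be identified with $\mathcal O$ so that, on $C_c^\infty$:
\begin{itemize}
\item[a)] for $Y\in\mathfrak{gl}_4(\R)$, $\frac\hbar iY$ acts as a semiclassical differential operator with symbol $\tr(\xi Y)+O(K/S)$;
\item[b)] $\bu=\mathsf c\,\mathsf a+\mathsf a'$, where $\mathsf a$ and $\mathsf a'$ are semiclassical differential operators independent of $\Pi$, and $\mathsf a$ has principal symbol $\ba$.
\end{itemize}
\end{lemma}

\begin{proof}
We argue as in \cite{Kostant}, for any generic representation of $\GL_n(\R)$. Consider the algebra generated by $\hbar$ and the elements $\hat Y=\frac\hbar iY$, graded by $\deg\hbar=1$ and $\deg\hat E_{ab}=1+a-b$. The functional $D\mapsto DW(1)$ kills the homogeneous right ideal generated by the $\hat E_{ab}-\delta_{a+1,b}$ with $a<b$. The quotient is non-negatively graded. Modulo $\hbar$, it is the ring of polynomials on the Hessenberg matrices with ones on the subdiagonal.

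Such a matrix is determined polynomially by its first $n-1$ columns and its characteristic polynomial. By induction on the degree, each $\hat E_{ab}$ is therefore congruent to a polynomial of degree at most $n$ in $\hbar$, the elements $\hat E_{a'b'}$ with $b'\le a'<n$, and the generators of the centre. The latter act by the coefficients of $\prod_j(x-\frac\hbar i\lambda_j)$, where $\lambda$ is the infinitesimal character.

Since $YW(g)=(gYg^{-1})(gW)(1)$, this expresses $\hat YW(g)$ through derivatives along $\GL_{n-1}g$. The principal symbol is $\tr(g^{-1}\xi^\circ g\,Y)$, where $\xi^\circ$ is the Hessenberg matrix with the given cotangent coordinates and that characteristic polynomial. For $\Sigma_\infty$ the polynomial is $x^4+O(K/S)$, which proves a).

For $\Pi_\infty$ the polynomial is $x^3-\mathsf cx$. As $\mathsf c$ has degree two, it enters at most linearly. The row $y=e_3h$ is constant on $\GL_2h$, so $\mathcal J\Pi(\hat Y)\mathcal J^{-1}$ is a differential operator, affine in $\mathsf c$. Its symbol is $\tr(\zeta Y)$, for a matrix $\zeta$ with characteristic polynomial $x^3-\mathsf cx$. Differentiating the definition of $\mathcal J$ gives
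\[
\hat Y=\mathcal J\Pi(\hat Y)\mathcal J^{-1}-yY\bu+\tfrac{\hbar}{2i}\tr Y\qquad(Y\in\mathfrak{gl}_3(\R)).
\]
Hence $\bu$ has the stated form, and its symbol $u$ satisfies $\zeta=\xi_3+uy$. Now
\[
\det(x-\zeta)=\det(x-\xi_3)-y\,\mathrm{adj}(x-\xi_3)\,u,
\]
so $\ba=\partial u/\partial\mathsf c$ satisfies $y\,\mathrm{adj}(x-\xi_3)\ba=x$. This says $y\ba=0$, $y\xi_3\ba=1$ and $y\xi_3^2\ba=\tr\,\xi_3$, which is \eqref{eq:a} because $\tr\,\xi=0$.
\end{proof}

Let $\rho$ be a self-adjoint quantization, with compactly supported kernel, of a fixed non-zero real bump function on $\mathcal O$. Its support is specified in Section \ref{sec:archtrans}. Then $\|\rho\|_{\rm HS}^2\asymp S^6$.

Let $J_\infty=\SO(4)$. Let $V_\infty$ be the sum of the $\SO(4)$-types of highest weight at most $SC^\epsilon$, and $\mathsf P$ the projection onto it. The subquotient theorem gives $\dim V_\infty\lesssim S^6$. By a), $\|(1-\mathsf P)\rho\|_{\rm HS}=O(C^{-\infty})$. Put $\phi_W=\mathcal J^{-1}\rho^2W$. By the lemma and its proof, this family is tame of size $O(S^6)$. By \eqref{eq:Zinf},
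\[
Z_\infty(s)=\tr\big(\rho\,|S^6\det|^{s-1}\rho\big)+O(C^{-\infty})\ll S^{6\,\mathrm{Re}(s)},\qquad Z_\infty(1/2)\asymp S^3 .
\]
Collecting all places, \eqref{eq:z} holds, and
\begin{equation}\label{eq:D}
X_0=\frac{K^6Q^2}{S^6},\qquad
D\lesssim\frac{S^6}{\vol(\cX_\infty)}\cdot\begin{cases}q^5&\text{for Choice I},\\q^4&\text{for Choice II}.\end{cases}
\end{equation}

We record two localization properties. First, $F_X=\mathsf P\rho F^\rho$, where $F^\rho$ is defined like $F_X$ but using $\mathcal J^{-1}\rho W$, with $W$ running over an orthonormal basis of $\mathcal K$. From the definition, $(\bu-u_\infty)F^\rho(h,u)=F^{[\rho,\bu]}(h,u)$. By b), $[\rho,\bu]$ is $R\hbar$ times an operator of the same kind as $\rho$. Hence, with $r=R\hbar$,
\begin{equation}\label{eq:star}
\|F^\rho(h,u)\|_*^2:=\big\|(1+|\bu-u_\infty|^2/r^2)^2F^\rho(h,u)\big\|^2
\end{equation}
is still dominated by a mass of size $\lesssim m$.

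Second, $R^{-2}(1+|\bu|^2)$ has a bounded symbol, and is elliptic on the support of $\rho$. Apply its powers and their parametrices to $\rho$. It follows that the part of our families with $1+|u_\infty|\asymp U$ has size $O((CU)^{-\infty})$ unless
\begin{equation}\label{eq:usize}
RC^{-\epsilon}\le1+|u_\infty|\le RC^\epsilon .
\end{equation}

\section{Local orthogonality estimates}\label{sec:local}

\subsection{Primes dividing $q$}

Let $\cE_0={}^te_4e_4$. Let $\cE=\binom wb(v,a)\in\mathrm M_4(\F_p)$ be an idempotent of rank one, where $v$ is a row and $w$ a column of length three, so that $vw+ab=1$. Let $\mathcal A$ be the span of all non-empty products of $\cE_0$ and $\cE$. Let $G_1$ be the group generated by the unipotent elements of $1+\mathcal A$.

On $V^\natural$, write $\mathsf I$, $\mathsf Z$ and $\mathsf Z'$ for the projections onto the invariants of $G_1$, of the torus $\{1+(z-1)\cE_0\}$, and of the torus $\{1+(z-1)\cE\}$. The first commutes with the other two, and $\mathsf Z$ is the identity on $V^{\St}$. We embed $V^{\St}$ isometrically in the functions on flags $\mathsf y\subset\mathsf l\subset\F_p^3$.

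\begin{proposition}\label{prop:finite}
Suppose that $(a,b)\ne(0,0)$. Then $\|\mathsf Z(1-\mathsf I)\mathsf Z'\|\ll p^{-1/2}$. Moreover, for $\bx\in V^{\St}$,
\[
\|\mathsf I\bx\|^2\le\sum_{\mathsf yw=0}|\bx(\mathsf y,\mathsf l)|^2\quad\text{if }a\ne0,\qquad
\|\mathsf I\bx\|^2\le\sum_{v\in\mathsf l}|\bx(\mathsf y,\mathsf l)|^2\quad\text{if }b\ne0 .
\]
\end{proposition}

\begin{proof}
Let $G_0$ be the group of invertible elements of $1+\mathcal A$. For the first claim, it suffices to consider an irreducible representation of $G_0$ that is non-trivial on $G_1$. Each torus will have at most three independent fixed vectors, so we need only bound inner products of unit fixed vectors. We use Weil's bounds for Kloosterman sums and for character sums in one variable \cite{Weil}.

\emph{Case $ab\ne0,1$.} Here $G_0\cong\GL_2(\F_p)$. The tori are $\mathrm{diag}(z,1)$ and its conjugate by a matrix $\gamma$ with no zero entry.

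In a principal series induced from $(\chi_1,\chi_2)$, possibly reducible, the fixed vectors are spanned by $\bar\chi_1(x_1)\chi_2(x_2)$ and possibly by functions supported on the two axes. An inner product involving one of the latter is $O(p^{-1/2})$. The remaining one is $O(p^{-1})$ times a character sum on $\mathbb P^1(\F_p)$ in four pairwise independent linear forms. This sum is $O(p^{1/2})$ unless $\chi_1=\chi_2=1$. In that case the functions on the axes already span the fixed vectors modulo constants.

A cuspidal representation, with character $\theta$ of $\F_{p^2}^\times$, has the single fixed vector $\bar\theta$ in its Weil model. Up to a diagonal factor, $\gamma=\left(\begin{smallmatrix}1&c_1\\0&1\end{smallmatrix}\right)\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)\left(\begin{smallmatrix}1&c_2\\0&1\end{smallmatrix}\right)$ with $c_1c_2\ne0,1$. Up to sign, the inner product is
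\[
\frac1{p(p^2-1)}\sum_{x,y\ne0}\theta(x/y)\,\psi\big(c_1\mathrm Nx+\mathrm{Tr}(x\bar y)+c_2\mathrm Ny\big)
=\frac1{p-1}\sum_{c_1\mathrm Nt+\mathrm{Tr}\,t+c_2=0}\theta(t).
\]
This circle is non-degenerate, and it neither contains $0$ nor has centre $0$. It is therefore parametrized by $t=t_0(x-\iota_1)/(x-\iota_2)$, $x\in\mathbb P^1(\F_p)$, with $\iota_1,\iota_2\notin\F_p$ distinct and non-conjugate. Weil's bound applies again.

\emph{Case $ab=0$.} Here $G_0$ is a Borel subgroup of $\GL_2(\F_p)$, and the representation is on functions on $\F_p^\times$. One fixed vector is a multiplicative character. The other is a multiplicative character times a non-trivial additive character. Their inner product is a normalized Gauss sum.

\emph{Case $ab=1$.} Here $vw=0$. The group $G_1$ is a Heisenberg group if $v,w\ne0$, and has order $p$ or $1$ otherwise. The first torus scales the two generating root groups by $z$ and $z^{-1}$. The second torus is its conjugate by an element of $G_1$ with non-zero component in each root group present. A representation induced from a character of $G_1$ gives a normalized Kloosterman or Ramanujan sum. In a Schr\"odinger representation, the fixed vectors are a multiplicative character $\chi$ and possibly the delta function at $0$. We obtain the sum $p^{-1}\sum_x\chi(x+x_0)\bar\chi(x)\psi(y_0x)$ with $x_0y_0\ne0$, and trivial terms. All are $O(p^{-1/2})$.

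For the second claim, decompose $V^\natural$ under $n(\F_p^3)$. As $V^\natural$ is a quotient of the functions on planes in $\F_p^4$, its invariants have dimension at most $2(p^2+p+1)<p^3$. They are thus orthogonal to $V^{\St}$.

The eigenspace for $u\mapsto\psi(yu)$, $y\ne0$, has dimension at most $(p^2+1)/(p-1)<p^2-1$. Let $U_{\mathsf y}\subset H(\F_p)$ be the unipotent radical of the stabilizer of $\mathsf y=\langle y\rangle$. The stabilizer of $y$ permutes the $p^2-1$ non-trivial characters of $U_{\mathsf y}$ transitively, so $U_{\mathsf y}$ acts trivially on this eigenspace.

Let $\mathsf E_{\mathsf y}$ be the projection onto the frequencies $0\ne y\in\mathsf y$. The forms $\|\mathsf E_{\mathsf y}\bx\|^2$ and $\sum_{\mathsf l}|\bx(\mathsf y,\mathsf l)|^2$ are invariant under the stabilizer of $\mathsf y$. Both factor through the $U_{\mathsf y}$-coinvariants of $\St$, which are irreducible. So they are proportional, and summing over $\mathsf y$ shows that they are equal. If $a\ne0$, then $G_1\supset1+\F_p(1-\cE_0)\cE\cE_0=n(\F_pw)$, which gives the first inequality. The second follows by transposition.
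\end{proof}

\subsection{The archimedean place}\label{sec:archtrans}

Let $\varrho_s\in\SO(4)$ be the rotation by the angle $s$ in the plane $\langle e_1,e_4\rangle$. Put $d=e_3$ and, for a row $d'$ of length three,
\[
A(\xi)=d\,\ba(\xi),\qquad B_s(\xi)=d'\,\ba(\varrho_s\xi\varrho_s^{-1}).
\]
Write $H_A$ for the Hamiltonian vector field of $A$.

\begin{lemma}\label{lem:nondeg}
For every $j\ge1$ there are $d'$, a point $\xi_0\in\mathcal O$ and an integer $j'\ge0$ such that $|H_A^jB_s(\xi)|\asymp|s|^{j'}$ for $(\xi,s)$ near $(\xi_0,0)$.
\end{lemma}

\begin{proof}
The function is rational in $\xi$, $\cos s$ and $\sin s$, and regular at $s=0$. It suffices to show that it is not identically zero for some $d'$. We then choose $\xi_0$ where its leading Taylor coefficient in $s$ does not vanish.

Take $\xi$ with $y=d$. After conjugating by $\GL_2$, we may assume that $\ba_0=\ba(\xi)$ has non-zero first coordinate. We have $y\ba=0$ identically. So where $y=d$ and $\ba=\ba_0$, the differential of $A$ is that of the linear function $-y\ba_0$, which generates conjugation by $n(\R\ba_0)$. This conjugation preserves $y$ and $\ba$. The trajectory through $\xi$ is therefore $\xi_t=n(t\ba_0)\xi n(-t\ba_0)$, up to the sign of $t$.

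Let $v=e_4\varrho_s$ with $s\ne0$ small, and let $w_t$ be the column with $v\xi_t^iw_t=\delta_{i,2}$ for $0\le i\le3$. Write $v\equiv c(t)e_4$ modulo the row space of $\xi_t$. The equations for $i=3$ and $i=2$ give $e_4\xi_t^2w_t=1/c(t)$. If $\lambda$ spans the kernel of $\xi$ and $e_4\lambda=1$, then $c(t)=v\lambda+t\,v\binom{\ba_0}0$, which is not constant. Hence $w_t$ has a pole. Since $\varrho_sw_t$ is the column $\ba(\varrho_s\xi_t\varrho_s^{-1})$ extended by $0$, some $B_s(\xi_t)$ is not a polynomial in $t$.
\end{proof}

Fix $j$, and take the symbol of $\rho$ to be supported close to $\xi_0$. For a small $\vartheta>0$, put
\[
\theta=\vartheta^{3j'+4},\qquad\Delta=\hbar^{4/(4j+3)}.
\]
Call $\bx\in\mathcal K$ \emph{periodic} if $\|\bx\|\ll1$ and, for each $d_0\in\{d,d'\}$, there are a row $\tilde d=d_0+O(\theta)$ and a scalar $\lambda$ of modulus one with
\[
\Big\|\exp\Big(\frac{i\Delta}{\hbar\,\mathsf c}\,\tilde d\,\bu\Big)\bx-\lambda\bx\Big\|\ll\Delta .
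\]

\begin{proposition}\label{prop:weyl}
Assume that $K/S\le\theta$, $1/R\le\theta$ and $\hbar\le\vartheta^{c}$, with $c$ large in terms of $j$ and $j'$. Let $g=\varrho_s+O(\theta)\in\SO(4)$, where $\vartheta^3\le|s|\le2\vartheta$. Then for periodic $\bx$ and $\bx'$,
\[
\langle g\rho\bx,\rho\bx'\rangle\ll\vartheta .
\]
\end{proposition}

\begin{proof}
Put $\by=\rho\bx$ and $\by'=\rho\bx'$. Let $\mathsf A=\mathsf c^{-1}\tilde d\,\bu$ be the operator attached to $\bx$ and $d$, and let $\mathsf A'$ be the one attached to $\bx'$ and $d'$. Their commutators with $\rho$ have norm $O(\hbar)$, so $\by$ and $\by'$ inherit the approximate eigenvector property. By Lemma \ref{lem:diff} and Egorov's theorem, $\mathsf A$ and $\mathsf B=g^{-1}\mathsf A'g$ have symbols $A+O(\theta)$ and $B_s+O(\theta)$ near $\xi_0$. These estimates hold with all derivatives.

All flows below run for a time $o(1)$. By Duhamel's formula and propagation of microsupport, we may thus cut off $\mathsf A$ and $\mathsf B$ outside a neighbourhood of the support of $\rho$, at a cost of $O(\hbar^\infty)$. They are then bounded self-adjoint pseudodifferential operators. Put
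\[
\mathcal A=e^{i\Delta\mathsf A/\hbar},\qquad\mathcal B=e^{i\Delta\mathsf B/\hbar},\qquad Y_0=\lfloor\Delta^{-1/(100j)}\rfloor .
\]

Averaging over the first $Y_0$ powers of $e^{i\Delta\mathsf A'/\hbar}$ and applying Cauchy--Schwarz gives
\begin{equation}\label{eq:first}
|\langle g\by,\by'\rangle|^2\ll Y_0^{-1}+\max_{0<|n_0|<Y_0}|\langle\mathcal B^{n_0}\by,\by\rangle| .
\end{equation}
For any unitary $\mathcal U$ we have $\langle\mathcal U\by,\by\rangle=\langle\mathcal A^{-n}\mathcal U\mathcal A^n\by,\by\rangle+O(|n|\Delta)$. The same argument therefore gives, for any integer $1\le Y\le1/\Delta$,
\begin{equation}\label{eq:vdC}
|\langle\mathcal U\by,\by\rangle|^2\ll Y\Delta+\Big|\frac1Y\sum_{|n|<Y}\Big(1-\frac{|n|}Y\Big)\langle\mathcal U^{-1}\mathcal A^{-n}\mathcal U\mathcal A^n\by,\by\rangle\Big| .
\end{equation}
We apply this $j-1$ times with $Y=Y_0$, and once more with $Y=\lfloor\Delta^{-1/2}\rfloor$. The operators that arise are
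\[
\mathcal U_0=\mathcal B^{n_0},\qquad\mathcal U_l=\mathcal U_{l-1}^{-1}\mathcal A^{-n_l}\mathcal U_{l-1}\mathcal A^{n_l}\quad(1\le l\le j).
\]

We claim that $\mathcal U_l=\mathcal U_l(1)$, where $\mathcal U_l(0)=1$ and
\[
\dot{\mathcal U}_l(t)=\frac i\hbar\,n_0\cdots n_l\,\Delta^{l+1}\,\mathsf B_l(t)\,\mathcal U_l(t),\qquad
\mathsf B_l(t)=\Big(\frac{\ad\,\mathsf A}{i\hbar}\Big)^l\mathsf B+O(\Delta^{1/2}),
\]
the error holding in every symbol seminorm. This is clear for $l=0$. Define $\mathcal U_l(t)$ by the same commutator formula and differentiate. We find
\[
n_l\Delta\,\mathsf B_l(t)=\mathcal U_{l-1}(t)^{-1}\big(\mathcal A^{-n_l}\mathsf B_{l-1}(t)\mathcal A^{n_l}-\mathsf B_{l-1}(t)\big)\,\mathcal U_{l-1}(t).
\]
Both conjugations are by flows of duration $O(\Delta^{1/2})$, so the claim follows from Egorov's theorem and Taylor's formula.

Put $\mathsf D=(\ad\,\mathsf A/i\hbar)^j\mathsf B$ and $\sigma=n_0\cdots n_{j-1}\Delta^{j+1}/\hbar$. By the choice of $\Delta$, we have $\Delta^{1/4}\le|\sigma|\le\Delta^{1/5}$ when $n_0,\dots,n_{j-1}$ are non-zero. Duhamel's formula gives
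\[
\mathcal U_j=e^{in_j\sigma\mathsf D}+O(\Delta^{1/5}).
\]
The last sum in \eqref{eq:vdC} is thus $\langle\mathcal F(\mathsf D)\by,\by\rangle+O(\Delta^{1/5})$, where $\mathcal F$ is a normalized Fej\'er kernel. On the spectrum of $\mathsf D$ it satisfies $|x\mathcal F(x)|\ll\Delta^{1/2}/|\sigma|\le\Delta^{1/4}$.

The symbol of $\mathsf D$ is $\pm H_A^jB_s+O(\theta)$. By Lemma \ref{lem:nondeg}, its modulus is $\gg\vartheta^{3j'}$ on the support of $\rho$. Dividing by this symbol, we write $\by=\mathsf D\by_1+O(\hbar\vartheta^{-O(1)})$ with $\|\by_1\|\le\vartheta^{-O(1)}$. Combining the steps,
\[
|\langle g\by,\by'\rangle|^{2^{j+1}}\ll Y_0^{-1}+\Delta^{1/5}\vartheta^{-O(1)} .
\]
This proves the proposition when $c$ is large.
\end{proof}

\section{Global computations and proof of Theorem \ref{thm:main}}\label{sec:global}

Fix $j\ge10/\beta$, and let $\eta>0$ be small in terms of $\beta$. We distinguish three ranges:
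\[
\text{(A)}\ \ q\le Q^2C^{-\eta},\qquad\text{(B)}\ \ Q^2C^{-\eta}<q<Q^2C^\eta,\qquad\text{(C)}\ \ q\ge Q^2C^\eta .
\]
By \eqref{eq:afe} and \eqref{eq:CS}, it suffices in each range to find $\eta_0>0$ for which $D\mathfrak m$ is smaller than $C$ by a fixed power.

\subsection{Pairs of branches}

Let $(h,u,x)$ and $(h',u',x')$ be branches through the same point. Then $hn(u)\kappa_x=z\gamma h'n(u')\kappa_{x'}$ with $\gamma\in G(\Q)$ and $z\in\A^\times$. We may assume that $z$ is a unit at all finite places, and we have $|z|^4=|\det h/\det h'|$. Given the first branch, the second is determined by the rational idempotent
\[
\gamma\cE_0\gamma^{-1}=\tbinom wb(v,a),\qquad(v,a)=e_4\gamma^{-1},\quad\tbinom wb=\gamma\,{}^te_4 .
\]
With $\Gamma=n(u')\kappa_{x'}\kappa_x^{-1}n(u)^{-1}$,
\begin{equation}\label{eq:branch}
(vh,a)=z\,e_4\Gamma,\qquad\tbinom{h^{-1}w}{b}=z^{-1}\Gamma^{-1}\,{}^te_4,\qquad vw+ab=1 .
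\end{equation}
The branches coincide exactly when $v=0$ and $w=0$. For branches in the support of $F_X$, we read off the following.
\begin{itemize}
\item At $2$ we have $\Gamma\equiv1\pmod2$, so $ab\ne0$.
\item At $p\mid q$, with Choice I, we have $\Gamma\in J_p$. So $p$ divides the first coordinate of $vh$ and the third coordinate of $h^{-1}w$.
\item At infinity, $vh$ and $a+vhu$ are $O(|z|)$, while $b$ and $h^{-1}w-ub$ are $O(|z|^{-1}(1+|u'|))$.
\end{itemize}

To bound $\mathfrak m$, we open the square, use $2|\langle\bx,\bx'\rangle|\le\|\bx\|^2+\|\bx'\|^2$ or a refinement of it, and unfold the first branch. This leaves a count of second branches, integrated against a mass $\mu$. By its \emph{average} we mean that integral divided by the size of $\mu$. The counts will involve at most two of the functions $\alpha$ of Corollary \ref{cor:lattice}, and $\htt\le(C(1+|u_\infty|)\alpha)^{O(1)}$. By \eqref{eq:Holder}, all these factors can be absorbed.

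In particular, on the part where $1+|u_\infty|\asymp U$, the average number of branches is $(CU)^{O(1)}$. By Section \ref{sec:arch}, the parts violating \eqref{eq:usize} contribute $O(C^{-\infty})$ to $I(X)$, and we discard them.

\subsection{The range (A)}

We make Choice I. Put $\vartheta=C^{-100\eta_0}$, with $\eta_0$ small in terms of $\eta$, $j$ and $j'$, and let $\theta$ and $\Delta$ be as in Section \ref{sec:archtrans}. Define $S$ by $X_0=q(\theta\vartheta)^{-2}$. Then $S/K\ge C^{\eta/7}$ and $R\gg Q^{1/3}\ge C^{\eta/6}$, so the assumptions of Proposition \ref{prop:weyl} hold. Let
\[
\cX_\infty=\{[x_1:x_2:x_3:1]:|x_1|\le\vartheta,\ |x_2|,|x_3|\le\theta\},
\]
and choose $\kappa_x=\varrho_s+O(\theta)$ at infinity, with $|s|\le\vartheta$. By \eqref{eq:D}, $D\lesssim C\vartheta$.

Say that two branches lie in the same \emph{bunch} if $v=0$. They then have the same $h$ and $x$. Their coordinates $u_\infty$ lie in one coset of $\Lambda_1(h)$, where $\Lambda_1=\{u\in\hat\Z^3:q\mid u_3\}$. Apply Corollary \ref{cor:lattice} to $\Lambda_1$ and the ball of radius
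\[
r\asymp T^2/S^3\asymp q^{1/2}/(K\theta\vartheta),
\]
and call the resulting function $\alpha_1$. Since $X\ge q$ and $qK\ge C^\beta$,
\begin{equation}\label{eq:sparse}
E^{1/3}\asymp r(qX)^{-1/3}\ll(Kq^{1/6}\theta\vartheta)^{-1}\le C^{-\beta/7}.
\end{equation}

Let $F^+$ be the sum of $F^\rho$ over a bunch, and let $\mathsf n^2$ be the sum of the quantities \eqref{eq:star} over that bunch. A ball of radius $r$ contains $O(\alpha_1)$ of the points $u_\infty$. Applying Cauchy--Schwarz pointwise in $L^2(\R^3;\Pi_\infty)$ gives $\|F^+\|^2\ll\alpha_1\mathsf n^2$.

Suppose that $\alpha_1\le1/\vartheta$. By \eqref{eq:sparse}, the points $u_\infty$ are then $r$-separated. The dual of $\Lambda_1(h)$ has covering radius
\[
\ll C^{-\beta/7}/(\vartheta r)\le\Delta\theta/r,
\]
because $\Delta\gg C^{-1/j}$. So for $d_0\in\{d,d'\}$ it contains a row $d^*=\Delta(2\pi\hbar\,\mathsf c)^{-1}(d_0+O(\theta))$. The number $\lambda=e^{2\pi id^*u_\infty}$ is the same for all branches of the bunch, and
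\[
|e^{2\pi id^*\bu}-\lambda|\ll\Delta\,|\bu-u_\infty|/r .
\]
The same use of Cauchy--Schwarz now shows that $F^+/\mathsf n$ is periodic.

Next we count the other bunches. Here $|z|\asymp1$. Each other bunch gives a non-zero vector $vh$ of $\Lambda_2(h)$, where $\Lambda_2=\{v\in\hat\Z^3:q\mid v_1\}$, and each $v$ occurs for $O(1)$ values of $a$. If $\kappa_{x'}\kappa_x^{-1}=\varrho_s+O(\theta)$ at infinity, the coordinates of $vh$ are $O(|s|+\theta)$, $O(\theta)$ and $O(\theta)$. The corresponding box has $E\asymp X\vartheta\theta^2/q\le\vartheta^{-1.01}$. The smaller box corresponding to $|s|\le\vartheta^3$ has $E\ll\vartheta^{0.99}$.

Call a bunch \emph{good} if $\alpha_1\le1/\vartheta$ and the smaller box contains no non-zero vector of $\Lambda_2(h)$. By Corollary \ref{cor:lattice}, the bad bunches have $\mu$-measure $\lesssim m\vartheta^{0.99}$.

Since $\mathsf P$ commutes with $\SO(4)$, we may omit it from $\Xi$. Split the rest into its good and bad parts. By Proposition \ref{prop:weyl}, the terms of two distinct good bunches have inner product $\ll\vartheta\,\mathsf n\mathsf n'$. So the good part contributes $\lesssim1+\vartheta\cdot\vartheta^{-1.01}$ to $\mathfrak m$. By \eqref{eq:Holder}, the bad part contributes $\lesssim\vartheta^{-1.01+0.99/4}$. Thus $\mathfrak m\lesssim\vartheta^{-4/5}$, and
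\[
D\mathfrak m\lesssim C\vartheta^{1/5}.
\]

\subsection{Amplification and counting}

In the ranges (B) and (C) we take
\[
\cX_\infty=\mathbb P^3(\R),\qquad S=KC^{\eta_0},\qquad L=C^{16\eta_0}.
\]
Write $\cL$ for any quantity $C^{O(\eta_0)}$, with an absolute constant in the exponent. Up to such factors, $R$ is $Q$ and $X$ is $Q^2$.

Let $\varpi\in[L,2L]$ be a prime not dividing $2qM$. By the Iwasawa decomposition, $F_X$ extends at $\varpi$ to a function of a lattice $\Lambda\subset\Q_\varpi^4$, transforming by the inverse of the central character. It is supported on \emph{split} lattices, that is, sums of a lattice in $\Q_\varpi^3$ and a lattice in $\Q_\varpi e_4$.

For $i=1,2$, let $T_i$ be $\varpi^{-i(4-i)/2}$ times the sum over the lattices in $\varpi^{-1}\Lambda$ that contain $\Lambda$ with index $\varpi^i$. Replacing $F_X$ by $T_iF_X$ multiplies the period by the $i$-th elementary symmetric function of the Satake parameters of $\Sigma$. As the twists tend to $0$, these two numbers tend to $2\lambda$ and $\lambda^2+2\lambda'$, with $|\lambda'|=1$. So one of them has modulus at least one.

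We compute $T_iF_X$ at $hn(u)$.
\begin{itemize}
\item If $\|u\|_\varpi\le1$, the split lattices give two Hecke operators for $H$. By (ii) their eigenvalues are $O(\varpi^{1+7/32})$. So $T_iF_X$ is a sum of two functions $F_{X'}$ with coefficients $O(\varpi^{-1/4})$, where $X'/X$ is a bounded power of $\varpi$.
\item If $\|u\|_\varpi=\varpi$, a split lattice must contain $\varpi^{-1}e_4$ and have the same set of last coordinates as $\Lambda$. There is one such lattice for $i=1$, and there are $\varpi+1$ for $i=2$. In the second case the corresponding spherical vectors of $\Pi_\varpi$ have mutual inner products $O(\varpi^{-2+7/16})$. In both cases the resulting local vector has squared norm $O(\varpi^{-3})$, on a set of measure at most $\varpi^3$.
\item If $\|u\|_\varpi>\varpi$, there is no split lattice.
\end{itemize}
For each $\varpi$, divide the chosen $T_iF_X$ by its eigenvalue, and average over the $\gg L^{1-\epsilon}$ primes $\varpi$. The new function has the same period as $F_X$. Its squared norm is dominated by a sum of masses of total size $\lesssim mL^{-1/2}$, at parameters within a factor $\cL$ of $Q^2$. On its support, $u_f$ has denominator $1$ or a single prime $\varpi$. From now on we use this function to form $\Xi$.

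\begin{lemma}\label{lem:count}
Let $q'$, $q''$ and $q_2$ divide $q$, with $(q'',q_2)=1$. Put $E_1=Q^2/q''$ and $E_2=Q/q'$. Consider the second branches for which $q_2\mid ab$, the row $vh$ lies in a prescribed plane modulo each $p\mid q''$, and the column $h^{-1}w$ lies in a prescribed plane modulo each $p\mid q'$. Their average number is $\lesssim\cL$ times
\[
\begin{cases}
(E_1/q_2+E_1^{2/3}+E_1^{1/3})(E_2+E_2^{1/3})&\text{for }v\ne0,\ w\ne0,\\
E_2+E_2^{1/3}&\text{for }v=0,\ w\ne0,\\
E_1/Q+(E_1/Q)^{1/3}&\text{for }v\ne0,\ w=0.
\end{cases}
\]
\end{lemma}

\begin{proof}
In \eqref{eq:branch} we have $|z|^{\pm1}\le\cL$. The denominators at the finite places can be fixed at a cost of $\cL$. Since $ab=1-vw\ne0$, the pair $(v,w)$ leaves $\lesssim1$ choices for $(a,b)$.

Suppose that $w\ne0$. At infinity, $h^{-1}w$ lies within $\cL Q$ of the line $\R u$ and has length at most $\cL Q^2$. We split dyadically, so that its length is about $\cL QY$, or at most $\cL Q$ when $Y=1$. By Corollary \ref{cor:lattice} applied to a cylinder, there are $\ll\cL\alpha Y(E_2+E_2^{1/3})$ such $w$.

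Now $|\varphi(h)|$ is invariant under the centre of $H(\R)$. After widening the range of the determinant, we may therefore average the count over $h\mapsto th$, $1\le t\le2$. For given $w$ and $b$, the condition $|t^{-1}h^{-1}w-ub|\le\cL Q$ holds on a set of $t$ of measure $\ll\cL/Y$. This cancels the factor $Y$.

Given $w$, the congruence $vw\equiv1\pmod{q_2}$ confines $v$ to a coset of a sublattice of index $q_2$, and $|vh|\le\cL$. Corollary \ref{cor:lattice}c) gives the first two bounds.

If $w=0$, then $ab=1$, so $|a|\le\cL$ and $|vhu|\le\cL$. By \eqref{eq:usize}, $vh$ then lies in a convex body of volume $\cL/Q$, which gives the third bound.
\end{proof}

\subsection{The range (B)}

We make Choice I and take $\eta_0=\eta$. Since $qQ\ge C^\beta$, we have $Q\ge C^{\beta/4}$. Lemma \ref{lem:count} applies to all other branches, with $q'=q''=q$ and $q_2=1$. Here $E_1\le\cL$ and $E_2\le\cL/Q$. So their average number is $\lesssim\cL Q^{-1/3}\le1$, provided that $\eta$ is small. Hence $\mathfrak m\lesssim L^{-1/2}=C^{-8\eta}$. Also $D\lesssim q^5S^6\le C^{1+7\eta}$, and so
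\[
D\mathfrak m\lesssim C^{1-\eta}.
\]

\subsection{The range (C)}

We make Choice II and take $\eta_0$ small in terms of $\eta$. For two distinct branches, let $q_2$ be the product of the primes $p\mid q$ dividing both $a$ and $b$. Since $a\ne0$, we have $q_2\le\cL Q$.

At $p\mid q$, apply $n(u)\kappa_x$ to the two corresponding terms $\bx$ and $\bx'$ of $\Xi$. Then $\bx$ lies in $V^{\St}$, and $\bx'$ is fixed by the torus attached to $\cE=\Gamma^{-1}\cE_0\Gamma$. Decompose both vectors using $\mathsf I$ and $1-\mathsf I$ at each $p\mid q/q_2$. Proposition \ref{prop:finite} gives
\[
|\langle\bx,\bx'\rangle|\lesssim\sum_{q_0q_1=q/q_2}q_0^{-1/2}\big(\|\mathsf I_{q_1}\bx\|^2+\|\mathsf I_{q_1}\bx'\|^2\big),
\]
where $\mathsf I_{q_1}$ is the product of the projections $\mathsf I$ over $p\mid q_1$. This is symmetric in the two branches, so we keep only the first term.

Factor $q_1=q'q''$, placing $p$ in $q'$ if $p\nmid a$ and $w\ne0$, and in $q''$ otherwise. In the latter case $p\nmid b$. By the second part of Proposition \ref{prop:finite}, $\|\mathsf I_{q_1}\bx\|^2$ is at most the sum of $\|\bx(\mathsf y,\mathsf l)\|^2$ over the flags modulo $q$ with
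\[
\mathsf y\,h^{-1}w\equiv0\pmod{q'},\qquad vh\in\mathsf l\pmod{q''}.
\]
Each flag carries its own mass, and the sizes add up to $\lesssim mL^{-1/2}$. We apply Lemma \ref{lem:count} to each flag and each factorization $q=q_0q'q''q_2$.

Since $q_2\le\cL Q$,
\[
q_0^{-1/2}\big(E_1/q_2+E_1^{2/3}+E_1^{1/3}\big)\ll\cL\big(Q^2(q'/q)^{1/2}+Q(q'/q)^{1/3}\big).
\]
Multiplying by $E_2+E_2^{1/3}$, the branches with $v\ne0$ and $w\ne0$ have weighted average number
\[
\lesssim\cL\,Q^2\big(Qq^{-1/2}+(Q/q)^{1/3}\big)\ll\cL\,Q^2C^{-\eta/3}.
\]
If $v=0$ or $w=0$, then $ab=1$. So $q=q_0q'$ in the first case, and $q=q_0q''$ in the second. The lemma bounds both contributions by $\cL Q^2q^{-1/3}\le\cL Q^2C^{-\eta/3}$.

Adding the diagonal, and taking $\eta_0$ small enough, we get $\mathfrak m\lesssim L^{-1/2}Q^2$. Finally $D\lesssim q^4S^6=C^{1+6\eta_0}Q^{-2}$, so
\[
D\mathfrak m\lesssim C^{1-2\eta_0}.
\]

In all three ranges we have shown that $|L(\Sigma\otimes\Pi,1/2)|^2\lesssim C^{1-\delta'}$, with $\delta'>0$ depending only on $\beta$. As the twists tend to $0$, the left side tends to $|L(\pi\otimes\Pi,1/2)|^4$. This proves Theorem \ref{thm:main}.\hfill$\square$

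\section{Application to subconvexity}\label{sec:app}

Let $f$ and $g$ be as in the Introduction. Since $N_g$ is squarefree and $g$ has trivial character, $\tau$ is not dihedral, and $\tau_p$ is a twist of the Steinberg representation for $p\mid N_g$. Take $q=N_g/(N_g,6N_f)$. Then $M\le6N_f^2$, $T\asymp\ell$ and $K\asymp k$. Moreover,
\[
C\asymp q^4k^2(k+\ell)^4,\qquad C(\pi\otimes\ad(\tau))\gg q^4k^2(k+\ell)^2(1+|\ell-k|)^2 .
\]
The last quantity is always $\gg C/k^2$, and it is $\gg C$ when $k\le\ell/2$.

\begin{proof}[Proof of Theorem \ref{thm:one}]
If $q\le C(\pi)$, then $C\ll C(\pi)^{O_B(1)}$ and the convex bound suffices. Otherwise $N_g\le6q^2$, $\ell\ll q^{2B}$ and $k\ll q$. So $q$ is at least a fixed power of $C$, and Theorem \ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
We have $N_g\min(k,\ell/k)\ge\max(N_g,\ell^\beta)\gg C^{3\beta'}$, for some $\beta'>0$ depending on $\beta$. If $N_f\ge C^{\beta'}$, the convex bound suffices. Otherwise $q\min(K,Q)\ge C^{\beta'}$ for large $C$, and Theorem \ref{thm:main} applies.
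\end{proof}

The proof of Theorem \ref{thm:one} applies equally to $\pi=\chi\boxplus\chi$.

\begin{corollary}
For every $B>0$ there is $\delta>0$ such that, if $\ell\le N_g^B$,
\[
L(\ad(\tau)\otimes\chi,1/2)\ll_B(N_g\ell)^{1/2-\delta}\,C(\chi)^{O_B(1)}
\]
for all unitary Hecke characters $\chi$. In particular, Hypothesis {\rm(H)} holds for the families considered in \cite[Theorem 1.2]{PV}.
\end{corollary}

The limit of the method can be seen in \eqref{eq:sparse}. The branches of a bunch are separated by a factor of about $Kq^{1/6}$ beyond their width. When $q$ and $K$ are both bounded this factor disappears, and Proposition \ref{prop:weyl} no longer applies.

\begin{thebibliography}{99}

\bibitem{Baruch} E. M. Baruch, \emph{A proof of Kirillov's conjecture}, Ann. of Math. 158 (2003).

\bibitem{Bernstein} J. Bernstein, \emph{$P$-invariant distributions on $\GL(N)$ and the classification of unitary representations of $\GL(N)$ (non-archimedean case)}, Lecture Notes in Math. 1041 (1984).

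\bibitem{BZ} J. Bernstein and A. Zelevinsky, \emph{Representations of the group $\GL(n,F)$, where $F$ is a local non-archimedean field}, Russian Math. Surveys 31 (1976).

\bibitem{BB} V. Blomer and F. Brumley, \emph{On the Ramanujan conjecture over number fields}, Ann. of Math. 174 (2011).

\bibitem{DFI} W. Duke, J. Friedlander and H. Iwaniec, \emph{Bounds for automorphic $L$-functions II}, Invent. Math. 115 (1994).

\bibitem{GJ} S. Gelbart and H. Jacquet, \emph{A relation between automorphic representations of $\GL(2)$ and $\GL(3)$}, Ann. Sci. \'Ec. Norm. Sup\'er. 11 (1978).

\bibitem{HMQ} R. Holowinsky, R. Munshi and Z. Qi, \emph{Hybrid subconvexity bounds for $L(\frac12,\mathrm{Sym}^2f\otimes g)$}, arXiv:1401.6695.

\bibitem{HN} Y. Hu and P. D. Nelson, \emph{Subconvex bounds for $\mathrm U_{n+1}\times\mathrm U_n$ in horizontal aspects}, arXiv:2309.06314.

\bibitem{Huang} B. Huang, \emph{Effective quantum unique ergodicity on the modular surface}, arXiv:2612.22318.

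\bibitem{HK} P. Humphries and R. Khan, \emph{$L^p$-norm bounds for automorphic forms via spectral reciprocity}, arXiv:2208.05613.

\bibitem{Jacquet} H. Jacquet, \emph{Distinction by the quasi-split unitary group}, Israel J. Math. 178 (2010).

\bibitem{JPSS} H. Jacquet, I. Piatetski-Shapiro and J. Shalika, \emph{Rankin--Selberg convolutions}, Amer. J. Math. 105 (1983).

\bibitem{JS} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic representations I}, Amer. J. Math. 103 (1981).

\bibitem{KS} H. Kim and P. Sarnak, Appendix 2 to H. Kim, \emph{Functoriality for the exterior square of $\GL_4$ and the symmetric fourth of $\GL_2$}, J. Amer. Math. Soc. 16 (2003).

\bibitem{Kostant} B. Kostant, \emph{On Whittaker vectors and representation theory}, Invent. Math. 48 (1978).

\bibitem{Li} X. Li, \emph{Upper bounds on $L$-functions at the edge of the critical strip}, Int. Math. Res. Not. (2010).

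\bibitem{Marshall} S. Marshall, \emph{Subconvexity for $L$-functions on $\mathrm U(n)\times\mathrm U(n+1)$ in the depth aspect}, arXiv:2309.16667.

\bibitem{Matringe} N. Matringe, \emph{Essential Whittaker functions for $\GL(n)$}, Doc. Math. 18 (2013).

\bibitem{Mitra} P. Mitra, \emph{The subconvexity problem for symmetric square $L$-functions in level aspect}, arXiv:2609.04155.

\bibitem{Munshi} R. Munshi, \emph{Subconvexity for symmetric square $L$-functions}, arXiv:1709.05615.

\bibitem{N1} P. D. Nelson, \emph{Subconvex equidistribution of cusp forms: reduction to Eisenstein observables}, Duke Math. J. 168 (2019).

\bibitem{N2} P. D. Nelson, \emph{Spectral aspect subconvex bounds for $\mathrm U_{n+1}\times\mathrm U_n$}, Invent. Math. 232 (2023).

\bibitem{N3} P. D. Nelson, \emph{Bounds for standard $L$-functions}, arXiv:2109.15230.

\bibitem{NV} P. D. Nelson and A. Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. 226 (2021).

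\bibitem{PV} A. Pal and C. de Vera-Piquero, \emph{Automorphic $\mathrm{SL}_2$-periods and the subconvexity problem for $\GL_2\times\GL_3$}, arXiv:2001.03186.

\bibitem{ST} K. Soundararajan and J. Thorner, \emph{Weak subconvexity without a Ramanujan hypothesis}, Duke Math. J. 168 (2019).

\bibitem{Weil} A. Weil, \emph{On some exponential sums}, Proc. Nat. Acad. Sci. USA 34 (1948).

\bibitem{Yang} L. Yang, \emph{Relative trace formula, subconvexity and quantitative nonvanishing of Rankin--Selberg $L$-functions for $\GL(n+1)\times\GL(n)$}, arXiv:2309.07534.

\bibitem{Zenz} P. Zenz, \emph{Effective quantum unique ergodicity for Hecke--Maass cusp forms}, arXiv:2612.24668.

\bibitem{Zworski} M. Zworski, \emph{Semiclassical analysis}, Grad. Stud. Math. 138, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
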